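\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathsf A}
\newcommand{\G}{\mathsf G}
\newcommand{\tr}{\mathsf t}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title[Quasicrystalline ground states]{Quasicrystalline ground states for the Lifshitz--Petrich energy with golden ratio of wave numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimizers of the energy per unit area with density
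$$\frac1{2\epsilon}\big((1+\Delta)(\tau^2+\Delta)u\big)^2-\frac r2u^2-\frac\gamma3u^3+\frac14u^4,\qquad x\in\R^2,$$
where $\tau$ is the golden ratio and $\gamma>0$. If $-\frac8{93}<r/\gamma^2<-\frac{39}{484}$ and $\epsilon>0$ is small, we prove that the minimum is attained by an analytic quasiperiodic function with tenfold symmetry, and by no periodic function. No symmetry or recurrence is imposed on the competitors. We also classify the almost periodic minimizers and find their limit as $\epsilon\to0^+$. The constant $-\frac8{93}$ is sharp: below it, the uniform state is a minimizer.
\end{abstract}
\maketitle

\section{Introduction and Main Result}

We consider the Lifshitz--Petrich energy
\begin{equation}\label{E}
E_\epsilon(u)=\limsup_{\varrho\to\infty}\frac1{|B_\varrho|}\int_{B_\varrho}\Big(\frac1{2\epsilon}(Lu)^2+W(u)\Big)dx,\qquad u\in C_b^5(\R^2),
\end{equation}
where $\epsilon,\gamma>0$, $r\in\R$ and
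$$L=(1+\Delta)(\tau^2+\Delta),\qquad \tau=\frac{1+\sqrt5}2,\qquad W(u)=-\frac r2u^2-\frac\gamma3u^3+\frac14u^4 .$$
A \textbf{ground state} is a minimizer of $E_\epsilon$ on $C_b^5(\R^2)$. The energy is local and invariant under all isometries of the plane. The question is whether its ground states can be quasicrystals.

N. D. Mermin and S. M. Troian \cite{MT} proposed that two competing wave numbers can stabilize quasicrystals in Landau theory. R. Lifshitz and D. M. Petrich \cite{LP} introduced \eqref{E}, with a general ratio of wave numbers, and it has become a standard model of soft quasicrystals. They let $\epsilon\to0$ and compared a finite list of patterns. Further comparisons by K. Jiang et al. \cite{JTZS} and S. Savitz et al. \cite{SBL} predict a decagonal phase for the golden ratio. Such comparisons bound the minimal energy only from above.

On the rigorous side, B. Braaksma et al. \cite{BIS} constructed quasiperiodic solutions of the Swift--Hohenberg equation, with no claim of minimality. Aperiodic ground states exist in lattice models built from tilings \cite{Ra}. They also occur for certain pair potentials, but together with periodic ones \cite{Su}; see the survey \cite{BL}. Recent theorems for isotropic energies establish periodic patterns, such as lamellae \cite{DR,Re} and the triangular lattice \cite{OA}. As far as we know, the situation is as follows.
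$$
\begin{array}{|c|c|c|c|}\hline
\text{Model}&\text{Pattern}&\text{Result}&\text{References}\\\hline
\text{perimeter and repulsion}&\text{lamellar}&\text{ground state}&\text{\cite{DR,Re}}\\\hline
\text{Swift--Hohenberg}&\text{quasiperiodic}&\text{critical point}&\text{\cite{BIS}}\\\hline
\text{Lifshitz--Petrich}&\text{quasiperiodic}&\text{best of a finite list}&\text{\cite{LP,JTZS,SBL}}\\\hline
\text{Lifshitz--Petrich}&\text{quasiperiodic}&\text{ground state}&\textbf{Open}\\\hline
\end{array}
$$

We settle the last line for an open set of parameters. A similar mechanism appears in the analysis of a fourth-order Schr\"odinger equation by X. Luo and T. Yang \cite{LY}, which builds on N. Boussa\"id et al. \cite{BFJ}. There the quadratic part of the energy is written as $\|(\Delta+1)u\|_2^2$, minimizers of small mass concentrate in frequency on the zero set of the symbol, and a solution of the Helmholtz equation beats the trivial level. We work with the zero set
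$$\Sigma=\Sigma_1\cup\Sigma_2,\qquad \Sigma_1=\{|\xi|=1\},\quad\Sigma_2=\{|\xi|=\tau\},$$
and complete the upper bound with a matching lower bound.

Let $p_0,\dots,p_4$ be the consecutive vertices of a regular pentagon with unit side and center $0$. The twenty vectors of $R=\{p_i-p_j:i\neq j\}$ lie on $\Sigma$. Let $\T$ be the quotient of $(\R/2\pi\Z)^5$ by its diagonal, and put
$$\A x=(p_j\cdot x)_{j},\qquad U(\theta)=a\sum_{i\ne j}e^{\mathrm i(\theta_i-\theta_j)},$$
where $a$ is the larger root of $93a^2-6\gamma a-r=0$. Let $\G$ be the group generated by $\theta\mapsto-\theta$ and the dihedral permutations of the indices. Through $\A$ it acts on $\R^2$ as the symmetry group of the decagon.

\begin{theorem}\label{T1}
Let $-\frac8{93}<r/\gamma^2<-\frac{39}{484}$. For every sufficiently small $\epsilon>0$ there are $k_\epsilon>0$ and a real analytic $\G$-invariant function $V_\epsilon$ on $\T$ such that the family
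$$\mathcal Q_\epsilon=\big\{x\mapsto V_\epsilon(\theta+\sqrt{k_\epsilon}\,\A Ox):\theta\in\T,\ O\in SO(2)\big\}$$
has the following properties.\\
\textbf{(1)} Every $u\in\mathcal Q_\epsilon$ is a ground state and solves $\epsilon^{-1}L^2u+W'(u)=0$.\\
\textbf{(2)} For each $\ell>0$ there is $c_\ell>0$ such that, for all $u\in C^5_b(\R^2)$,
$$E_\epsilon(u)\ge\min E_\epsilon+c_\ell\limsup_{\varrho\to\infty}\frac1{|B_\varrho|}\int_{B_\varrho}\min_{u'\in\mathcal Q_\epsilon}\|u-u'\|^2_{L^2(B_\ell(x))}\,dx .$$
\textbf{(3)} Every Bohr almost periodic ground state belongs to $\mathcal Q_\epsilon$. No ground state is periodic with respect to a lattice.\\
\textbf{(4)} As $\epsilon\to0^+$, we have $V_\epsilon\to U$ uniformly, $k_\epsilon=1+O(\epsilon^2)$ and
$$\min E_\epsilon\to e_0:=-10ra^2-40\gamma a^3+465a^4<0.$$
\end{theorem}

\begin{theorem}\label{T2}
Let $r/\gamma^2<-\frac8{93}$. For small $\epsilon>0$, the function $0$ is a ground state, and every ground state has zero mean square.
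\end{theorem}

\begin{remark}
The two theorems locate a discontinuous transition from the uniform state to the quasicrystal at $r/\gamma^2=-8/93$, in the limit $\epsilon\to0$. The endpoint $-39/484$ comes from our method, and the decagonal phase is expected to extend well beyond it. The smallness of $\epsilon$ depends on $r,\gamma$ and is not explicit.
\end{remark}

There are two main difficulties. \textbf{The first is a sharp lower bound when the spectrum lies on $\Sigma$.} With two circles there are resonant quadrilaterals other than parallelograms, and their contributions have no sign. We distribute the weight of each quadrilateral among its three pairings so that the energy becomes a sum of squares. This resembles the symmetrization of D. Foschi \cite{Fo} and the linear programming bounds of \cite{DGS}.

\textbf{The second is the passage to $\epsilon>0$.} The frequencies generated by $R$ are dense, so small divisors appear. We construct $V_\epsilon$ by a Newton scheme in which, following J. Moser \cite{Mo}, derivatives of the solution are used to factor the linearized operator. An augmented Lagrangian \cite{He} and Noether's conservation law then show that $V_\epsilon$ is an exact minimizer.

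Section 2 collects general estimates. Section 3 proves the lower bound for the limit energy, Section 4 constructs $V_\epsilon$, and Section 5 proves Theorems \ref{T1}--\ref{T2}.

\medskip\noindent\textbf{Notations:} $C_b^5$ consists of the real functions with bounded continuous derivatives up to order five, and $\mathcal U$ of the bounded uniformly continuous real functions on $\R^2$. We put $H=L(1-\Delta)^{-2}$, with symbol $\hat H$. A function $f$ on $\T$ is identified with $f(\A x)$. The operators $\nabla,\Delta$ act in $x$, and $\partial$ is the gradient in $\theta$. $\mathbf 1$ is a matrix of ones, and $c,C$ are positive constants.

\section{Preliminaries}

Fix radii $\varrho_n\to\infty$ and a free ultrafilter. For bounded $f$, let $\av f$ be the corresponding limit of the averages over $B_{\varrho_n}$, and let $\|f\|_p=\av{|f|^p}^{1/p}$. No constant will depend on these choices. The mean is translation invariant, and on $\mathcal U$ it commutes with convolution. By Bochner's theorem, elements of $\mathcal U^n$ have positive spectral measures, so Plancherel's formula is available. A multilinear Fourier multiplier is denoted by its symbol $q$. The mean of $q(v,\dots,v)$ depends only on the symmetrization of $q$ on $\{\sum\xi_i=0\}$.

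The characters of $\T$ are $e^{\mathrm in\cdot\theta}$ with $n\in\Z^5$, $\sum n_j=0$. Up to a rotation, their frequencies $\xi(n)=\sum n_jp_j$ run bijectively through $\Z[e^{2\pi\mathrm i/5}]$. A nonzero algebraic integer has norm at least one. An element of this ring with modulus one is a root of unity by Kronecker's theorem, and $\tau$ is a unit. Hence
\begin{equation}\label{dio}
|\xi(n)|\ge c/|n|\quad(n\ne0),\qquad \xi(n)\in\Sigma\iff\xi(n)\in R .
\end{equation}

Let $\M$ be the set of functions $y\mapsto U(\theta+\A O_\varphi y)$, where $O_\varphi$ is the rotation by $\varphi$. It is a compact manifold, finitely covered by $\T\times SO(2)$. Translations act on it by maps $\tr_y$, with generators $X_1,X_2$. The $O(2)$-invariant functions on $\M$ are the $\G$-invariant functions on $\T$. In particular $U$ corresponds to $m\mapsto m(0)$.

Write $J^nw=(\nabla^jw)_{j\le n}$. Differences of elements of $\M$, and tangent vectors to $\M$, are exponential polynomials of total multiplicity at most $40$. Restricting them to a generic line, we see that $m\mapsto J^{39}m(0)$ is an embedding.

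Let $P_j$ be a smooth radial multiplier, equal to $1$ near $\Sigma_j$ and supported in a thin annulus, whose width is fixed in Lemma \ref{sos}. For $v\in\mathcal U$ put $w_j=P_jv$, $w=w_1+w_2$ and
$$d=|v-w|+\min_{m\in\M}|J^{40}w-J^{40}m(0)|,\qquad \D(v)=\av{d^2+d^4},\qquad \N(v)=\av{(Hv)^2+(Hv)^4}.$$
Let $m(x)\in\M$ be the nearest point projection of $J^{39}w(x)$ when this jet lies in a tubular neighborhood of $\M$, and a fixed element otherwise. Let $\zeta(x)$ be a smooth $O(2)$-invariant cutoff of the jet, supported in that neighborhood and equal to $1$ near $\M$. For a function $f$ on $\M$ we set
$$f[v](x)=\zeta(x)f(m(x)),\qquad \omega_i=\nabla_im-X_i(m).$$
The quantities $w-U[v]$, $\nabla\zeta$, $\omega$ are functions of $J^{40}w$ which vanish on $\M$. Therefore
\begin{equation}\label{basic}
|v-U[v]|+|\nabla\zeta|\le Cd,\qquad |\omega|\le Cd\ \text{ on }\operatorname{supp}\zeta,\qquad d\ge c\ \text{ on }\{\zeta<1\}.
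\end{equation}

\begin{lemma}\label{transport}
For $f\in C^1(\M)$, $y\in\R^2$ and $2\le p\le4$,
\begin{gather*}
\|f[v](\cdot+y)-(f\circ\tr_y)[v]\|_p\le C\|f\|_{C^1}(1+|y|)^2\D^{1/p},\\
\|v(\cdot+y)-m(\cdot)(y)\|_p\le C(1+|y|)^2\D^{1/p}.
\end{gather*}
\end{lemma}
\begin{proof}
With $f_t=f\circ\tr_{(1-t)y}$ we have
\begin{equation}\label{ft}
\frac d{dt}f_t[v](x+ty)=\big(\zeta\,df_t[y\cdot\omega]+f_t(m)\,y\cdot\nabla\zeta\big)(x+ty).
\end{equation}
Integrate in $t$, and use \eqref{basic} and $|d\tr_y|\le C(1+|y|)$. The second estimate follows on taking $f=U$.
\end{proof}

A functional $\mathcal A$ is \emph{negligible} if there is a $\G$-invariant trigonometric polynomial $\psi$, with no frequency in $R$, such that
\begin{equation}\label{negl}
|\mathcal A(v)-\av{\psi[v]Hv}|\le C\big(\N^{1/2}\D^{1/2}+\N^{1/4}\D^{3/4}\big),\qquad v\in\mathcal U.
\end{equation}
A \emph{quadrilateral} is an element of $\Sigma^4$ with zero sum. A pair of vectors or a quadrilateral is \emph{pentagonal} if it lies in a rotation of $R$.

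\begin{lemma}\label{null}
The following functionals are negligible:\\
$(1)$ $\av{W(v)-W(w)}$;\\
$(2)$ $\av{w^2\,\mathsf n(D)w}$, if $\mathsf n$ is smooth and radial and vanishes to second order on $\Sigma$;\\
$(3)$ $\av{q(w,w,w,w)}$, if $q$ is a real smooth $O(2)$-invariant function on $\{\sum\xi_i=0\}$ such that $q=0$ at all quadrilaterals and $dq=0$ at the pentagonal ones.
\end{lemma}
\begin{proof}
We shall write each functional as $\av{Hv\,\Xi(v)}$. Here $\Xi$ is a sum of invariant multilinear operators of degree at most three, whose kernels are measures with all moments finite. Expand $\Xi(v)(x)$ around $m(x)$. Lemma \ref{transport} and H\"older's inequality give \eqref{negl} with $\psi=\Xi(U)$. It remains to check the frequencies of $\psi$.

In (1) and (2), $\Xi$ is a polynomial in $v,w$ followed by the multiplier $(1-P_1-P_2)/\hat H$ or $\mathsf n(P_1+P_2)/\hat H$. Both vanish on $\Sigma$.

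In (3) we claim that $q=\sum_i\hat H(\xi_i)q_i$ with smooth $q_i$, which can then be averaged over $O(2)$. This is a local statement. At a noncollinear quadrilateral the four functions $\hat H(\xi_i)$ have independent differentials, and Hadamard's lemma applies. At a collinear one the signed lengths $l_i$ cancel in pairs. On the torus $\{\xi_i=l_ie^{\mathrm i\varphi_i},\ i\le3\}$, the function $|\xi_4|^2-l_4^2$ depends on two angle differences. Its Hessian determinant is $-4l_1l_2l_3l_4<0$, so it equals $xy$ in Morse coordinates. A smooth function which vanishes on $\{xy=0\}$ is divisible by $xy$, and the claim follows.

At a pentagonal quadrilateral, $dq=0$ means that the vector $q_i\nabla\hat H(\xi_i)$ is independent of $i$. Thus all $q_i$ vanish in the noncollinear case, and they cancel in antipodal pairs in the collinear case. Summing over the quadrilaterals in $R$ gives $\av{\psi P_jU}=0$ for $j=1,2$. Since $\psi$ is $\G$-invariant, it has no frequency in $R$.
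\end{proof}

The next lemma shows that a functional which is stationary at $U$ is quadratically small in terms of $d$, even for fields with defects.

\begin{lemma}\label{noether}
Let $\mu$ be a positive radial measure with all moments finite. Let $\mathsf r:\mathcal U\to\mathcal U$ commute with isometries, and put $\mathsf r_0(m)=\mathsf r(m)(0)$ for $m\in\M$. Suppose that, for all $m\in\M$ and $z\in\mathcal U$,
\begin{equation}\label{taylor}
\begin{gathered}
\Big|\mathsf r(m+z)(0)-\mathsf r_0(m)-\int K_y(m)z(y)\,d\mu(y)\Big|\le\vartheta\int(z^2+z^4)\,d\mu,\\
\|\mathsf r_0\|_{C^{20}(\M)}+\sup_y\|K_y\|_{C^{20}(\M)}\le\vartheta .
\end{gathered}
\end{equation}
Suppose also that, for all $Z\in C^\infty(\T)$ and all linear maps $\mathsf B$ from $\R^2$ to the Lie algebra of $\T$,
\begin{equation}\label{stat}
\frac d{dt}\Big|_{t=0}\int_\T\mathsf r\big((U+tZ)(\theta+(\A+t\mathsf B)\,\cdot)\big)(0)\,d\theta=0 .
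\end{equation}
Then $|\av{\mathsf r(v)}-\av{\mathsf r(U)}|\le C_\mu\vartheta\,\D(v)$ for all $v\in\mathcal U$.
\end{lemma}
\begin{proof}
By averaging, we may take $K$ to be $O(2)$-equivariant. Condition \eqref{stat} with $\mathsf B=0$ reads
\begin{equation}\label{EL}
\int K_y\circ\tr_{-y}\,d\mu(y)=0 .
\end{equation}
We discard errors $O(\vartheta\D)$. They are all estimated by \eqref{basic}, Lemma \ref{transport} and the Cauchy--Schwarz inequality. Expanding around $m(x)$, we replace $\av{\mathsf r(v)}$ by
$$\av{\mathsf r_0[v]}+\int\big\langle K_y[v]\big(v(\cdot+y)-(U\circ\tr_y)[v]\big)\big\rangle d\mu(y).$$
By \eqref{EL}, $\|\int K_y[v](\cdot-y)d\mu\|_2\le C\vartheta\D^{1/2}$, so $v(\cdot+y)$ can be replaced by $U[v](\cdot+y)$. Now insert \eqref{ft} with $f=U$, translate by $-ty$, and replace $K_y[v](\cdot-ty)$ by $(K_y\circ\tr_{-ty})[v]$. Summing over repeated indices, we are left with
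\begin{equation}\label{red}
\big\langle\zeta\big(\mathsf r_0(m)+\Theta^i[\omega_i]\big)\big\rangle,\qquad
\Theta^i=\int\!\!\int_0^1y_i\,\tr_{-ty}^*\big(K_y\,d(U\circ\tr_y)\big)\,dt\,d\mu(y).
\end{equation}

Let $\mathcal L_i$ be the Lie derivative along $X_i$. Integration in $t$ and \eqref{EL} give the conservation law $\mathcal L_i\Theta^i=d\mathsf r_0$. The $d\theta$-components of $\Theta^i$ have zero average over $\T$, by \eqref{stat} with $Z=0$. So does the $d\varphi$-component, whose integrand is odd under $(\theta,y)\mapsto(-\theta,-y)$.

On one-forms with character $n$ in $\theta$, we have $\mathcal L_j=\mathrm i(O_\varphi^{-1}\xi(n))_j+N_j$. Here $N_j$ sends $d\theta$ to a multiple of $d\varphi$, and $d\varphi$ to $0$. By \eqref{dio}, $\mathcal L=\mathcal L_1^2+\mathcal L_2^2$ is therefore invertible for $n\neq0$, with inverse $O(|n|^3)$. The same holds on functions. Put
$$b^i=\mathcal L^{-1}\mathcal L_i\mathsf r_0,\qquad g^{ij}=\mathcal L^{-1}(\mathcal L_j\Theta^i-\mathcal L_i\Theta^j).$$
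These descend to $\M$, are $O(\vartheta)$ in $C^1$, and satisfy
$$\mathsf r_0=\av{\mathsf r(U)}+X_ib^i,\qquad \Theta^i=db^i+\mathcal L_jg^{ij}.$$
The chain rule and Cartan's formula give
\begin{align*}
\nabla_i\big(\zeta b^i(m)\big)&=\zeta\big(X_ib^i+db^i[\omega_i]\big)+O(\vartheta d^2),\\
\nabla_j\big(\zeta g^{ij}[\omega_i]\big)&=\zeta\,(\mathcal L_jg^{ij})[\omega_i]+O(\vartheta d^2).
\end{align*}
The left sides have zero mean. Hence \eqref{red} equals $\av{\mathsf r(U)}+O(\vartheta\D)$.
\end{proof}

\section{The exact lower bound of the limit energy}

In this section $0\le\alpha<\frac14$ and
\begin{equation}\label{par}
\beta=\frac{31}{12}-\frac{5\alpha}9,\qquad\gamma=9\beta a,\qquad r=(20\alpha-18\beta)a^2 .
\end{equation}
Then $e_0=-100\alpha a^4$, and $r/\gamma^2=8(60\alpha-93)/(93-20\alpha)^2$ increases from $-\frac8{93}$ to $-\frac{39}{484}$. Thus Theorem \ref{T1} corresponds to $\alpha>0$. Counting closed polygons in $R$ gives $\av{U^2}=20a^2$, $\av{U^3}=120a^3$ and $\av{U^4}=1860a^4$, so $\av{W(U)}=e_0$.

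A vector $\mathbf k\ne0$ is the sum of at most four unordered pairs from $\Sigma$. One lies in $\Sigma_1$ (type 1), one lies in $\Sigma_2$ (type 2), and two are mixed and are mirror images of each other (type 3). Type $j$ occurs when $s=|\mathbf k|^2\in I_j$, where
$$I_1=[0,4],\qquad I_2=[0,4\tau^2],\qquad I_3=[\tau^{-2},\tau^4].$$
Let $S_j$ be the sum of the endpoints of $I_j$. We look for a matrix indexed by the four pairs,
$$F(s)=\begin{pmatrix}A_1&Q&G_1&G_1\\Q&A_2&G_2&G_2\\G_1&G_2&A_3&B\\G_1&G_2&B&A_3\end{pmatrix}\ge0 .$$

For a quadrilateral, let $s,t,u$ be the numbers $|\xi_1+\xi_j|^2$, $j=2,3,4$. Their sum is $\sum|\xi_i|^2$. Each of the three pairings selects an entry of $F$, and we want these entries to add up to $3$. For quadrilaterals other than parallelograms this means
\begin{equation}\label{cross}
\begin{aligned}
G_1(s)+G_1(t)+G_1(u)&=3&&\text{if } s+t+u=3+\tau^2,&&stu=\tau^2,\\
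G_2(s)+G_2(t)+G_2(u)&=3&&\text{if } s+t+u=1+3\tau^2,&&stu=\tau^4,\\
Q(s)+B(t)+B(u)&=3&&\text{if } s+t+u=2+2\tau^2,&&tu=\tau^2,
\end{aligned}
\end{equation}
with $s,t,u\ge0$. Indeed, if $|\xi_1|=|\xi_2|=|\xi_3|=l$, then in complex notation
$$(\xi_1+\xi_2)(\xi_2+\xi_3)(\xi_3+\xi_1)=\xi_1\xi_2\xi_3(|\xi_4|^2/l^2-1).$$
In the third case, $t$ and $u$ equal $(\sqrt{\tau^2-s/4}\pm\sqrt{1-s/4})^2$.

The ten pairs $\pm\xi$ in $R$ are the edges of the complete graph on $p_0,\dots,p_4$. For two edges $\xi,\xi'$, the set $\{|\xi+\xi'|^2,|\xi-\xi'|^2\}$ is as follows.
\begin{equation}\label{pent}
\begin{array}{|c|c|c|c|}\hline
\text{Type}&\text{Equal}&\text{Adjacent}&\text{Disjoint}\\\hline
1&\{0,4\}&\{\tau^2,3-\tau\}&\{\tau^{-2},2+\tau\}\\\hline
2&\{0,4\tau^2\}&\{1,3+4\tau\}&\{2+\tau,\tau^4\}\\\hline
3&&\{1,3+2\tau\},\ \{\tau^2,3+\tau\}&\{\tau^{-2},\tau^4\}\\\hline
\end{array}
\end{equation}
Let $T$ consist of these numbers together with $3$ and $3\tau^2$. Fix a small $\delta>0$, and put $b=\frac{3-\alpha}2-\delta$ and $F_*=\mathbf 1+\delta I$. For $p\in T$ define $F_p$ as follows.
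\begin{itemize}
\item[(a)] For $p=0$, take $A_1=A_2=\frac32$, $Q=3-2b$, $A_3=1$ and $G_1=G_2=B=0$.
\item[(b)] For $p=1,\tau^2$, three pairs are pentagonal and the fourth forms an equilateral triangle. All diagonal entries are $2b$. Entries between two different pentagonal pairs are $\frac{3+b}2$, and the other entries are $\beta$.
\item[(c)] For $p=\tau^{-2},2+\tau,\tau^4$, two types are pentagonal. Entries within either of them are $b$, and entries between them are $-b$. The remaining type is decoupled from them and keeps its block of $F_*$.
\item[(d)] For the other $p\in T$, take $F_*$ and set the rows and columns of one type to zero. This is type 1 for $3-\tau,3,4$, type 2 for $3\tau^2,3+4\tau,4\tau^2$, and type 3 for $3+\tau,3+2\tau$.
\end{itemize}
All $F_p$ are positive semidefinite. In (a) and (b) they are positive definite, since $1<b<\frac32$ and $2b(b+1)>\beta^2$.

\begin{lemma}\label{table}
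There is a smooth $F\ge0$ which satisfies \eqref{cross}, equals $F_p$ near each $p\in T$, and obeys
\begin{equation}\label{diag}
A_j(t)+A_j(S_j-t)\le2b,\qquad t\in I_j .
\end{equation}
It is positive definite except on small intervals around the points $p$ in \textup{(c)} and \textup{(d)}, on which it equals $F_p$.
\end{lemma}
\begin{proof}
\textbf{(1) A discontinuous solution.} Each off-diagonal entry at a given point belongs to at most one triple in \eqref{cross}. The triple $(\tau^2,\tau^2,\tau^{-2})$ in the first line, $(1,1,\tau^4)$ in the second, and $(2+\tau,1,\tau^2)$ and $(0,\tau^{-2},\tau^4)$ in the third already have the correct sum.

The table lists all other entries of the $F_p$ which differ from $1$ and occur in a triple. After each $p$ we give the other two members of its triple. They are roots of explicit quadratic equations, rounded to three decimals.
$$
\begin{array}{|c|ll|}\hline
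G_1=\beta&1:\ 0.662,\ 3.956&\\\hline
G_2=\beta&\tau^2:\ 0.453,\ 5.783&\\\hline
Q=\beta&1:\ 0.453,\ 5.783&\tau^2:\ 0.662,\ 3.956\\\hline
G_1=0&3-\tau:\ 0.508,\ 3.728&3:\ 0.392,\ 2.226\\
&2+\tau:\ 0.474,\ 1.526&4:\ 0.809,\ 0.809\\\hline
G_2=0&\tau^{-2}:\ 4.236,\ 4.236&2+\tau:\ 0.391,\ 4.845\\
&3+\tau:\ 0.385,\ 3.851&3+2\tau:\ 0.525,\ 2.093\\\hline
Q=0&\tau^{-2}:\ 0.406,\ 6.448&3-\tau:\ 0.488,\ 5.366\\
&3:\ 0.751,\ 3.485&4:\ 1.618,\ 1.618\\\hline
B=0&3+\tau:\ 0.567,\ 2.051&3+2\tau:\ 0.420,\ 0.580\\\hline
\end{array}
$$
Let $T'$ be the set of these $29$ new points. It is disjoint from $T$, and no sum of two of its elements equals $S_1=4$, $S_2\approx10.472$ or $S_3\approx7.236$.

For $p\in T'$, let $F_p$ have diagonal $\frac74$. If a listed entry has the value $x$, give the other two entries of its triple the value $\frac{3-x}2$. Let all remaining off-diagonal entries be $1$. Outside $T\cup T'$ use $F_*$. Then \eqref{cross} holds.

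The points of $T\cap I_j$ at which $A_j$ was changed are symmetric under $t\mapsto S_j-t$, and they satisfy \eqref{diag}. Elsewhere the left side of \eqref{diag} is at most $\frac{11}4+\delta$. This is less than $2b$, because $\alpha<\frac14$.

We check that $F_p>0$ for $p\in T'$. Outside the first three rows of the table, exactly one of $G_1,G_2,Q,B$ equals $\frac32$. Then $F_p\ge\mathbf1+(\frac34-\frac{\sqrt2}2)I$. At the other four points, $B$ and one $G_j$ equal $x=\frac{3-\beta}2\in(0,1)$. There $A_3>B$, and positivity reduces to that of
$$\begin{pmatrix}7/4&1&x\\1&7/4&1\\x&1&7/8+x/2\end{pmatrix}.$$
The Schur complement of the middle entry is positive, since $\frac{33}{28}(\frac{17}{56}+\frac x2)>\frac{16}{49}\ge(x-\frac47)^2$.

\textbf{(2) Smoothing.} Let $\chi_*$ increase smoothly from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$. Put $\chi_n(x)=\chi_*(n^{-1}\log\log|x|^{-1})$ for $|x|<1$ and $\chi_n(x)=0$ otherwise, and let
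$$F=F_*+\sum_{p\in T\cup T'}\chi_n(\cdot-p)(F_p-F_*).$$
For large $n$, positivity and \eqref{diag} hold by convexity. The equations \eqref{cross} can fail only near the finitely many triples considered above.

Along each curve in \eqref{cross}, the distances of $s,t,u$ from such a triple are bounded by fixed powers of one another. Hence the three cutoffs differ by $O(1/n)$, and they all equal $1$ near the triple. The error is therefore $O(1/n)$, and it is smooth with compact support in a punctured neighborhood.

Each of these triples has a member $p\in T'\cup\{0,1,\tau^2\}$, near which $F$ is positive definite uniformly in $n$. One member determines the triple, so the error is a function of this member. Subtract it from the corresponding entry near $p$, with a factor $\frac12$ if $p$ is repeated.
\end{proof}

Let $\kappa$ be a smooth nondecreasing odd function, with $\kappa(x)=x$ near $0$ and $\kappa(x)=1$ for $x\ge\frac12$. Denote by $\kappa(w_1,w_2)$ the bilinear operator with symbol $\kappa(\xi\wedge\xi')$, and put
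$$Y=\big(w_1^2,\ w_2^2,\ 2w_1w_2,\ 2\kappa(w_1,w_2)\big).$$

\begin{lemma}\label{sos}
There are radial multipliers $\Pi_0,\Pi_1,\Pi_2$, equal to $1$ at $|\xi|=0,1,\tau$ respectively and supported nearby, and a quartic form $\mathcal S'\ge0$, such that
$$\mathcal S=\frac\alpha4\|\Pi_0w^2-20a^2\|_2^2+\frac\beta4\sum_{j=1}^2\|\Pi_jw^2-6aw_j\|_2^2+\frac14\mathcal S'$$
has the following properties.\\
$(1)$ $\mathcal S-\av{W(v)}+e_0$ is negligible.\\
$(2)$ Let $\mathsf n$ be a smooth row of multipliers with $\mathsf n(0)=0$, such that $\mathsf n(D)Y=0$ whenever $v\in\M$. Then $\|\mathsf n(D)Y\|_2^2\le C\mathcal S'$ for all $v$.
\end{lemma}
\begin{proof}
The proof has three steps.

\textbf{(1) Parallelograms.} Define a matrix on the ten edges with the entries
$$\tfrac32-\alpha,\qquad -\tfrac14+\tfrac\alpha6-\delta,\qquad 2\delta$$
for equal, adjacent and disjoint edges. The last two relations have the joint eigenvalues $(6,3)$, $(1,-2)$, $(-2,1)$, so this matrix is positive semidefinite.

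Let $\chi$ be the convolution square of an even nonnegative bump, with $\chi(0)=1$ and very small support. It is positive definite, $\chi<1$ away from $0$, and $\chi''(0)<0$. For $\xi,\xi'\in\Sigma$, write the angle between their lines as $\varphi_0+\varphi$, where $\varphi_0$ is the nearest multiple of $\pi/5$. Let $h(\xi,\xi')$ be $\chi(\varphi)$ times the matrix entry for the same lengths and the angle $\varphi_0$. Then $h$ is a smooth positive semidefinite kernel, because it is a rotational average of the matrix tested against translates of the bump.

For a pair of type $j$ with $t=|\xi+\xi'|^2$, put
$$\sigma_j(t)=3-A_j(t)-A_j(S_j-t)-\alpha-h(\xi,\xi').$$
This function is even and $\pi$-periodic in the angle. Hence it is smooth on $I_j$ and symmetric under $t\mapsto S_j-t$. Near the angles of equal and of disjoint edges it equals $(\frac32-\alpha)(1-\chi)$ and $2\delta(1-\chi)$ respectively. Elsewhere it is positive by \eqref{diag}. Let
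\begin{gather*}
\lambda_1=(4-t)(t-3+\tau)^2,\qquad\lambda_2=(4\tau^2-t)(t-3-4\tau)^2,\\
\lambda_3=(t-3-\tau)^2(t-3-2\tau)^2,
\end{gather*}
and add $\sigma_j(t)\lambda_j(t)/(\lambda_j(t)+\lambda_j(S_j-t))$ to $A_j(t)$. Now
\begin{equation}\label{paral}
\alpha+h(\xi,\xi')+A_j(t)+A_j(S_j-t)=3 .
\end{equation}
Near the endpoints of $I_3$, also subtract from $B$ the increment of $A_3$, multiplied by a cutoff which equals $1$ near these endpoints. Restore \eqref{cross} by changing $Q$ near $0$. If the cutoff has small support, $F$ stays positive definite near $0$. The matrix $F(0)$ is unchanged.

\textbf{(2) Positivity.} In the variables $Y$, the matrix $F$ becomes
$$\hat F=\begin{pmatrix}A_1&Q&G_1\\Q&A_2&G_2\\G_1&G_2&(A_3+B)/2\end{pmatrix}\oplus\frac{A_3-B}{2\kappa^2},$$
where $\kappa^2$ is regarded as a function of $s$ on $\Sigma_1\times\Sigma_2$. Near the endpoints of $I_3$, the last entry is smooth and positive, and $A_3+B$ is constant. Extend the entries smoothly to neighborhoods of the $I_j$. Choose the annuli of $P_1,P_2$ so thin that the spectra of the components of $Y$ lie in these neighborhoods. At each $s$ we consider only the components that can occur.

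For a small $\delta'>0$, let $\Pi_0=\chi(\sqrt s/\delta')$, $\Pi_1=\chi((s-1)/\delta')$ and $\Pi_2=\chi((s-\tau^2)/\delta')$. Put
$$\tilde F=\hat F-\beta(\Pi_1^2+\Pi_2^2)(\mathbf 1\oplus0)-\Pi_0^2\hat F(0).$$
Near $0$ we have $\tilde F\ge csI$, if $\delta'$ is small. We claim that, near each $p>0$ in \eqref{pent},
\begin{equation}\label{quad}
\tilde F(s)\ge c\big(\tilde F(p)+(s-p)^2I\big),\qquad\tilde F(p)\ge0 .
\end{equation}
In (c) and (d), this follows from the exact double zeros of the increments. At the endpoints of $I_3$ we use the increment of $A_1$ or $A_2$. In (b), the new diagonal entries of the three pentagonal pairs equal $A=\frac{13}4-\frac76\alpha+\delta$, and $A+3+b=3\beta$. Thus
$$F(p)-\beta\mathbf 1=\big(A-\tfrac{3+b}2\big)\big(I-\tfrac13\mathbf 1\big)\oplus A',\qquad A'\ge2b-\beta>0 .$$
On the pentagonal block we have $F'(p)=0$, and the off-diagonal entries are constant. So \eqref{quad} holds for small $\delta'$.

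At all other points $\tilde F$ is positive definite. In each case, $\ker\tilde F(p)$ is spanned by the Fourier coefficients of $Y$ at any one frequency with $|\mathbf k|^2=p$, as $v$ runs through $\M$.

Let $\mathcal S_h$ be the quartic form with symbol $\Pi_0(s)^2h$. Here $h$ is evaluated at the directions of $\xi_1-\xi_2$ and $\xi_3-\xi_4$, on the circles near which these two pairs lie. The Fourier series of $h$ expresses $\mathcal S_h$ as a sum of squares. We set
$$\mathcal S'=\mathcal S_h+\av{Y\cdot\tilde F(-\Delta)Y}.$$
Assertion (2) follows from the lower bounds for $\tilde F$ and the description of its kernels.

\textbf{(3) The symbol.} Consider the quartic part of $4\mathcal S$ at a quadrilateral. If $s=0$, its symbol is $\alpha+h$. If $s>0$, it is the selected entry of $F(s)$. For small $s$ this uses that $\xi_1-\xi_2$ and $\xi_3-\xi_4$ are parallel, and that $\alpha+h$ equals the entry of $F(0)$ at parallel directions. By \eqref{cross}, \eqref{paral} and continuity, the symmetrized symbol equals $1$ at every quadrilateral.

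Its differential vanishes at the pentagonal ones. Indeed, $h$ is stationary at multiples of $\pi/5$, and $ds=0$ where $s=0$. The entries of $\hat F$ between pentagonal types are stationary at the other points of \eqref{pent}, except for the last entry at the endpoints of $I_3$. That entry is multiplied by two vanishing factors $\kappa$. At the other pentagonal pairs $\kappa$ is locally constant.

By \eqref{par}, the terms of lower degree in $\mathcal S$ agree with those of $\av{W(w)}-e_0$, up to a functional as in Lemma \ref{null}(2). Assertion (1) now follows from Lemma \ref{null}.
\end{proof}

\begin{lemma}\label{rigid}
If $\alpha>0$, then $\D\le C(\mathcal S+\N)$.
\end{lemma}
\begin{proof}
Call $f$ \emph{controlled} if $\|f\|_2^2\le C(\mathcal S+\N+\sqrt{\N\D})$. Derivatives of controlled functions with bounded spectrum are controlled. So are $Lw$ and, by Hadamard's lemma, all $q(w,w)$ with $q=0$ on $\Sigma^2$.

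\textbf{(1)} \emph{If a symmetric polynomial $q$ vanishes at all pentagonal pairs, then $q(w,w)$ is controlled.}

On $\Sigma_1\times\Sigma_2$ the sum $\mathbf k$ does not vanish, and we can write $q=\mathsf n_3(\mathbf k)+\mathsf n_4(\mathbf k)\kappa$ with smooth coefficients. Lemma \ref{sos}(2) applies to this part.

On $\Sigma_j^2$, regard $q$ as a symmetric Laurent polynomial in $\xi,\xi'\in\mathbb C$. It is divisible by $(\xi+\xi')\mathcal P(s)$, where $\mathcal P$ has simple zeros at the five positive numbers in row $j$ of \eqref{pent}. The quotient is a polynomial in $\xi+\xi'$ and $(\xi\xi')^{\pm1}$. With $\nabla_\pm=\nabla_1\pm\mathrm i\nabla_2$, it thus suffices to control $\nabla\mathcal P(-\Delta)(\nabla_+^nw_j)^2$ for $n\ge0$. For $n=0$ this is Lemma \ref{sos}(2). Induction applies, since $\|\nabla_\pm f\|_2=\|\nabla f\|_2$ and
$$\nabla_-(\nabla_+^{n+1}w_j)^2+\tau^{2j-2}\nabla_+(\nabla_+^nw_j)^2=2\nabla_+^{n+1}w_j\,\nabla_+^n(\Delta+\tau^{2j-2})w_j .$$

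\textbf{(2)} Choose a polynomial $q_0$ in $s$ which equals $1$ at $0$ and vanishes at the other points of \eqref{pent}. Up to rotation, there are three unordered pentagonal pairs with sum in $\Sigma_j$. For each of them choose a symmetric rotation invariant polynomial $q_{j\nu}$, equal to $1$ at that pair and to $0$ at all other pentagonal pairs.

By Lemma \ref{sos}(2), $q_0(w,w)-\Pi_0w^2$ and $3q_{j\nu}(w,w)-\Pi_jw^2$ are controlled. Hence so are
\begin{equation}\label{loc}
q_0(w,w)-20a^2,\qquad q_{j\nu}(w,w)-2aw_j .
\end{equation}
Up to controlled errors, each $w_j$ is a linear combination of $w$ and $\Delta w$.

Take a nonnegative Schwartz function $\mathsf k$ with integral one and spectrum in $\{\Pi_0>\frac12\}$. Then $\mathsf k*w^2-20a^2$ is controlled. Since $w$ has bounded spectrum, $|\nabla^nw|^2\le C_n(1+|\cdot|)^{-3}*\mathsf k*w^2$.

\textbf{(3)} Put $Z=\nabla_+^5w$. The expressions $\operatorname{Im}(\overline{\nabla^\mu Z}\,\nabla^\nu Z)$ vanish for every real field with spectrum in a rotation of $R$, since $Z$ then has constant phase modulo $\pi$. By Step (1) they are controlled.

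Fix a sufficiently large order of differentiation $n$. There is a controlled $\eta\ge0$ which dominates these expressions and the derivatives of $Lw$ and of \eqref{loc} up to order $n$, and such that $|J^nw|^2\le C(1+\eta)$. Let $d'=d-|v-w|$. Where $\eta$ is not small, we have $d'^2+d'^4\le C\eta^2$.

Suppose that $\eta(x)$ is small. The symbols of $\nabla_+^5$ and $L$ generate the unit ideal. Hence the first quantity in \eqref{loc} bounds the jet of $Z$ at $x$ from below. After a rotation we then have $\operatorname{Im}\nabla^\mu Z(x)=O(\eta)$ for all the indices considered.

The polynomials $\operatorname{Im}\xi^5$ and $(1-|\xi|^2)(\tau^2-|\xi|^2)$ have exactly twenty common zeros in $\mathbb C^2$, namely the points of $R$, and all are simple. So they generate the ideal of $R$. By linear algebra, the jet of $w$ at $x$, up to any order fixed before $n$, is within $O(\eta)$ of the jet at $0$ of a real field $\sum_{i\ne j}a_{ij}e^{\mathrm i(p_i-p_j)\cdot y}$. Now \eqref{loc} gives
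$$\sum|a_{ij}|^2=20a^2+O(\eta),\qquad a_{il}a_{lj}=a\,a_{ij}+O(\eta)\quad(i,j,l\text{ distinct}).$$
Some $|a_{ij}|$ is bounded below, and hence all are. Multiplying two relations for the same triangle gives $|a_{ij}|=a+O(\eta)$. The relations with $l=0$ then give $a_{ij}=ae^{\mathrm i(\theta_i-\theta_j)}+O(\eta)$ for some $\theta$. Thus $d'(x)\le C\eta(x)$.

Finally $\|v-w\|_p\le C\|Hv\|_p$. We obtain $\D\le C(\mathcal S+\N+\sqrt{\N\D})$, and the lemma follows.
\end{proof}

\begin{proposition}\label{limit}
Let $0<\alpha<\frac14$. There is a $\G$-invariant trigonometric polynomial $\psi$, with no frequency in $R$ and with $H\psi=-W'(U)$, and there is $M>0$, such that
$$\mathcal E_0(v):=\av{W(v)+\psi[v]Hv+M(Hv)^2}\ge e_0+c\,\D(v),\qquad v\in\mathcal U .$$
\end{proposition}
\begin{proof}
Lemmas \ref{sos}--\ref{rigid} and Young's inequality give $\psi$ such that
\begin{equation}\label{pre}
\mathcal I(v):=\av{W(v)+\psi[v]Hv}-e_0\ge c\,\D(v)-C\N(v).
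\end{equation}
We remove the quartic part of $\N$ by truncation. Let $v_A=\max(-A,\min(v,A))$, $f_A=v-v_A$ and
$$I_A=\av{v^4-v_A^4}\ge A^3\|f_A\|_1+A^2\|f_A\|_2^2+\|f_A\|_4^4 .$$
The map $v\mapsto\psi[v]$ has uniformly bounded values and is Lipschitz for $\|\cdot\|_2$. Hence, for $A\ge A_0$ with $A_0$ large,
\begin{gather*}
\mathcal I(v)\ge\mathcal I(v_A)+\tfrac1{16}I_A-\|Hv\|_2^2,\qquad \D(v)\le C(\D(v_A)+I_A),\\
\N(v_A)\le CA^2\big(\|Hv\|_2^2+\|f_A\|_2^2\big).
\end{gather*}
Therefore $\mathcal I(v)\ge c\D(v)-CA^2\|Hv\|_2^2-CA^2\|f_A\|_2^2$, with constants independent of $A$. The sum of $A^2\|f_A\|_2^2$ over $A=2^jA_0$, $j\ge1$, is at most $C\av{v^41_{|v|>A_0}}\le C\D(v)$. Averaging over $1\le j\le n$, with $n$ large and fixed, proves the inequality.

Since $U$ minimizes $\mathcal E_0$, the first variation gives $H\psi=-W'(U)$.
\end{proof}

\section{Existence of the quasiperiodic solution}

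From now on $0<\alpha<\frac14$. Put $L_k=(1+k\Delta)(\tau^2+k\Delta)$ and $\Psi_0=(1-\Delta)^{-2}\psi$, so that $L\Psi_0=-W'(U)$. In this section $V,\Psi,g,z$ are real $\G$-invariant functions on $\T$.

We first separate the slowly varying phase shifts. Let $\mathsf P$ be the projection onto the frequencies $|\xi(n)|<\frac14$, and let $\Lambda f=\mathsf P(f\partial U)/(10a^2)$. Distinct points of $R$ are at distance at least $1/\tau$, and $\av{\partial U\otimes\partial U}=10a^2I$. Hence $\Lambda(\phi\cdot\partial U)=\phi$ whenever $\phi=\mathsf P\phi$. Define
$$f=(1-\Delta)^{-2}g,\qquad\phi=|\nabla|^{-1}\Lambda f,\qquad z_0=f-\Lambda f\cdot\partial U,\qquad z=T_Vg=\phi\cdot\partial V+z_0 .$$
Here $\Lambda f$ is odd, so it has zero mean. We have $\|g\|_2\simeq\|\nabla\phi\|_2+\|z_0\|_2+\|Lz_0\|_2$, and
\begin{equation}\label{TV}
T_V=\big(I+\partial(V-U)\cdot\Lambda\big)T_U,\qquad T_U^{-1}z=(1-\Delta)^2\big(z+((|\nabla|-1)\Lambda z)\cdot\partial U\big).
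\end{equation}

Suppose that $L_kV=\epsilon\Psi$ with $\epsilon\ge0$, and let $\F=L_k\Psi+W'(V)$. Write $[L_k,\phi]Z=L_k(\phi\cdot Z)-\phi\cdot L_kZ$, and put
\begin{gather*}
\rho=L_kz_0+[L_k,\phi]\partial V=L_kz-\epsilon\,\phi\cdot\partial\Psi,\\
q(\phi',\phi)=\big\langle(\phi'\cdot\partial\Psi)[L_k,\phi]\partial V+(\phi'\cdot\partial V)[L_k,\phi]\partial\Psi\big\rangle .
\end{gather*}
Using $W''(V)\partial V=\partial\F-L_k\partial\Psi$, we find
\begin{multline}\label{hess}
\big\langle W''(V)z^2+2\rho\,\phi\cdot\partial\Psi+\epsilon(\phi\cdot\partial\Psi)^2\big\rangle\\
=\big\langle W''(V)z_0^2+2z_0[L_k,\phi]\partial\Psi\big\rangle+q(\phi,\phi)+\av{(z+z_0)\,\phi\cdot\partial\F}.
\end{multline}

Integration by parts writes $q(\phi',\phi)$ as $\av{\phi'_i\,\mathsf j_{ij}\cdot\nabla\phi_j}$ plus terms in which both $\phi'$ and $\phi$ are differentiated. Taking $\phi'$ constant and $\phi$ arbitrary gives
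$$\operatorname{div}\mathsf j_{ij}=\partial_iV\partial_j\F-\partial_jV\partial_i\F .$$
The field $\mathsf j_{ij}$ is odd. By \eqref{dio} we can write $\mathsf j_{ij}=\nabla^\perp\mathsf s_{ij}+\nabla\Delta^{-1}\operatorname{div}\mathsf j_{ij}$, with a finite loss of derivatives. The first part contributes $-\av{\mathsf s_{ij}\nabla^\perp\phi_i'\cdot\nabla\phi_j}$.

Thus \eqref{hess} equals $\mathcal K_{V,\Psi}(g)+\mathcal R(g)$, where $\mathcal R$ collects the terms containing $\F$, and $\mathcal K_{V,\Psi}$ involves only $z_0$ and derivatives of $\phi$. The form $\mathcal K_{V,\Psi}$ and the map $g\mapsto\rho$ are built from bounded Fourier multipliers and multiplications. They are bounded on $L^2$, and they depend continuously on $k$ and on $V,\Psi\in C^N$, for large $N$.

\begin{lemma}\label{coer}
For $(V,\Psi,k,\epsilon)=(U,\Psi_0,1,0)$ we have $\mathcal K_{U,\Psi_0}(g)+C\|\rho\|_2^2\ge c\|g\|_2^2$.
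\end{lemma}
\begin{proof}
We may assume that $g$ is a trigonometric polynomial. For $v=U+tz$, write $m(x)=(\A x+t\dot\theta,t\dot\varphi)+O(t^2)$. The terms of order $t^2$ in Proposition \ref{limit}, together with \eqref{basic}, give
$$\big\langle W''(U)z^2+2\dot\theta\cdot\partial\psi\,Hz+2M(Hz)^2\big\rangle\ge c\big(\|\nabla\dot\theta-\dot\varphi\A O_{\pi/2}\|_2^2+\|z-\dot\theta\cdot\partial U\|_2^2\big).$$
Since $\A^T\A$ is scalar, the first term on the right controls the symmetric gradient of $\A^T\dot\theta$. By Korn's inequality it controls $\|\dot\varphi\|_2^2$, and hence $\|\nabla\dot\theta\|_2^2$. As $\phi=\Lambda z$ and $z_0=z-\phi\cdot\partial U$, the right side is at least $c(\|\nabla\phi\|_2^2+\|z_0\|_2^2)$.

On the other hand, $\|\dot\theta-\phi\|_2\le C\|g\|_2$. So $\dot\theta\cdot\partial\psi$ differs from $(1-\Delta)^2(\phi\cdot\partial\Psi_0)$ by $O(\|g\|_2)$ in $L^2$. Here $\rho=Lz$ and $\F=0$. By \eqref{hess}, the left side is at most $\mathcal K_{U,\Psi_0}(g)+C\|\rho\|_2\|g\|_2$. We conclude with $\|Lz_0\|_2\le\|\rho\|_2+C\|\nabla\phi\|_2$ and Young's inequality.
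\end{proof}

\begin{proposition}\label{kam}
Fix $N$. For small $\epsilon>0$ there are $k=1+O(\epsilon^2)$ and a real analytic $\G$-invariant $V$ such that, with $\Psi=L_kV/\epsilon$,
$$L_k\Psi+W'(V)=0,\qquad\Big\langle\Psi\,\frac{dL_k}{dk}V\Big\rangle=0 .$$
Moreover $(V,\Psi)\to(U,\Psi_0)$ in $C^N(\T)$ as $\epsilon\to0^+$.
\end{proposition}
\begin{proof}
Let $k=1+\epsilon^2t$, with $t$ in a fixed compact interval, and let $\F(V)=\epsilon^{-1}L_k^2V+W'(V)$.

\textbf{(1) Approximate solution.} Insert $V^0=U+\sum_{j=1}^{n_0}\epsilon^jV_j$. The equations are $L^2V_1=-W'(U)$ and $L^2V_{j+1}+W''(U)V_j=f_j$, where $f_j$ depends on $t$ and $V_1,\dots,V_{j-1}$. By \eqref{dio}, the invariant kernel of $L$ is spanned by $P_1U$ and $P_2U$.

The first equation is solved by $LV_1=\Psi_0$. By Lemma \ref{coer}, $\av{W''(U)z^2}$ is positive definite on the kernel. So the kernel component of $V_j$ can be chosen to make the next equation solvable. For any $n_0$ we obtain trigonometric polynomials $V^0$ of bounded degree, with $\F(V^0)=O(\epsilon^{n_0})$ and $L_kV^0/\epsilon=\Psi_0+O(\epsilon)$.

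\textbf{(2) Approximate inverse.} Let $\mathsf K_V$ be the symmetric operator of the form $\epsilon^{-1}\|\rho\|_2^2+\mathcal K_{V,\Psi}$, and let $\mathsf R_V$ be that of $\mathcal R$. By \eqref{hess},
\begin{equation}\label{conj}
T_V^*\F'(V)T_V=\mathsf K_V+\mathsf R_V .
\end{equation}
Lemma \ref{coer} and continuity give $\mathsf K_{V^0}\ge c$ on $L^2$ for small $\epsilon$.

Let $|\cdot|_\sigma$ and $\|\cdot\|_{(\sigma)}$ be the $\ell^2$ norms of the Fourier coefficients with the weights $e^{\sigma|n|}$ and $(1+|n|)^{N'}e^{\sigma|n|}$, where $N'$ is large and fixed. Conjugation by $e^{\sigma|n|}$ leaves Fourier multipliers unchanged. It changes multiplication by a trigonometric polynomial of bounded degree and size by $O(\sigma)$. So it changes $\mathsf K_{V^0}$ by $O(\sigma/\epsilon)$.

If $\sigma\le\epsilon^2$ and $\|V-V^0\|_{(\sigma)}\le\epsilon^2$, then also $\mathsf K_V-\mathsf K_{V^0}=O(\epsilon)$ for $|\cdot|_\sigma$. Hence $\mathsf K_V^{-1}$ is uniformly bounded for this norm.

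\textbf{(3) Iteration.} Put $g=-\mathsf K_V^{-1}T_V^*\F(V)$ and $z=T_Vg$. By \eqref{conj},
$$\F(V)+\F'(V)z=(T_V^*)^{-1}\mathsf R_Vg .$$
By \eqref{dio} and \eqref{TV}, the operators $T_V$, $T_V^*$, $(T_V^*)^{-1}$ and $\mathsf R_V$ lose finitely many derivatives, and $\mathsf R_V$ is linear in $\F(V)$. We pay for these losses by decreasing $\sigma$.

Let $\sigma_j=\frac12\epsilon^2(1+2^{-j})$, $V^{j+1}=V^j+z$ and $\mathsf e_j=\|\F(V^j)\|_{(\sigma_j)}$. As long as the iterates stay within $\epsilon^2$ of $V^0$, we get
$$\|V^{j+1}-V^j\|_{(\sigma_{j+1})}\le C(2^j/\epsilon)^\nu\mathsf e_j,\qquad \mathsf e_{j+1}\le C(2^j/\epsilon)^\nu\mathsf e_j^2,$$
where $\nu$ does not depend on $n_0$. Take $n_0\ge\nu+3$. The numbers $x_j=C(2^{j+1}/\epsilon)^\nu\mathsf e_j$ satisfy $x_{j+1}\le x_j^2$ and $x_0=O(\epsilon^3)$. So the iteration converges, uniformly in $t$, to an analytic solution with $\|V-V^0\|_{(\epsilon^2/2)}=O(\epsilon^3)$. It depends continuously on $t$.

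\textbf{(4) Choice of $k$.} Separating the frequencies in $R$ from the others, we find
$$\Big\langle\Psi\,\frac{dL_k}{dk}V\Big\rangle=\epsilon\big(c_1t+c_2+O(\epsilon)\big).$$
Here $c_1=\|\frac{dL_k}{dk}\big|_{k=1}U\|_2^2>0$, and $c_2$ depends only on $\Psi_0$. Take $t$ in the interval of radius one around $-c_2/c_1$, and apply the intermediate value theorem.
\end{proof}

\section{Proof of Theorems \ref{T1}--\ref{T2}}

\noindent\textbf{Proof of Theorem \ref{T1}-(1),(2):}

Let $V=V_\epsilon$, $k=k_\epsilon$ and $\Psi$ be given by Proposition \ref{kam} with $N=40$. Put $\psi_\epsilon=(1-\Delta)^2\Psi$ and $H_k=L_k(1-\Delta)^{-2}$. For $u\in C^5_b$ write $u(x)=v(\sqrt kx)$, and consider
$$\mathcal E(v)=\frac1{2\epsilon}\|L_kv\|_2^2+\av{W(v)}.$$
Since $V-U$ is small in $C^1$, the contraction principle in $\mathcal U$ gives a unique $\tilde v$ with
$$v=\tilde v+(V-U)[\tilde v].$$
Put $\Phi=(1-\Delta)^{-2}\psi_\epsilon[\tilde v]$. Completing the square, we have
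$$\mathcal E(v)=\Big\langle W(v)+\psi_\epsilon[\tilde v]H_kv-\frac\epsilon2\Phi^2\Big\rangle+\frac1{2\epsilon}\|L_kv-\epsilon\Phi\|_2^2 .$$
If $2M\epsilon\le1$, it follows that
\begin{equation}\label{aug}
\mathcal E(v)\ge\mathcal E_\epsilon(\tilde v):=\Big\langle W(v)+\psi_\epsilon[\tilde v]H_kv-\frac\epsilon2\Phi^2+M\big(H_kv-\epsilon(1-\Delta)^{-2}\Phi\big)^2\Big\rangle .
\end{equation}
Equality holds for $\tilde v=U$, that is, for $v=V$. We apply Lemma \ref{noether} to the difference $\mathsf r$ of the densities of $\mathcal E_\epsilon$ and $\mathcal E_0$.

\emph{Condition \eqref{taylor}.} Both densities are polynomials of degree at most four in $(1-\Delta)^{-j}\tilde v$ and in the bounded functions $(1-\Delta)^{-j}f[\tilde v]$. Here $0\le j\le4$, and $f$ is $V-U$, $\psi_\epsilon$ or $\psi$. Each $f[\tilde v]$ is a smooth compactly supported function of finitely many convolutions of $\tilde v$ with Schwartz kernels. The kernel of $(1-\Delta)^{-1}$ is integrable and decays exponentially. As $\epsilon\to0$, the coefficients converge, and $V-U\to0$ and $\psi_\epsilon\to\psi$ in $C^{36}$. Taylor's formula thus gives \eqref{taylor}, with a fixed $\mu$ and with $\vartheta\to0$.

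\emph{Condition \eqref{stat}.} It holds for $\mathcal E_0$, because $U$ is a minimizer. Along the variations in \eqref{stat}, the two sides of \eqref{aug} differ by a quadratic form in $L_kv-\epsilon\Phi=O(t)$. So it suffices to show that $\mathcal E$ is stationary with respect to $V$ and $\A$. Stationarity in $V$ is the first equation of Proposition \ref{kam}.

The derivative in $\A$ is a $\G$-invariant linear function of $\mathsf B$. The Lie algebra of $\T$ is the sum of two inequivalent, absolutely irreducible representations of $\G$, so the only invariant $\mathsf B$ are the multiples of $\A$. In this direction the derivative vanishes by the second equation of Proposition \ref{kam}.

Lemma \ref{noether} and Proposition \ref{limit} now give, for small $\epsilon$,
\begin{equation}\label{final}
\mathcal E(v)-\mathcal E(V)\ge\mathcal E_0(\tilde v)-e_0-C\vartheta\D(\tilde v)\ge\frac c2\,\D(\tilde v).
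\end{equation}
This holds for every choice of the mean, which proves (1).

By \eqref{basic}, $v=V[\tilde v]+O(d)$, where $d$ is formed from $\tilde v$. Apply Lemma \ref{transport} with $f=V$ and integrate over $y$ in a ball. The mean of the squared local distance in (2) is then at most $C_\ell\D(\tilde v)$. Choose the radii $\varrho_n$ so that they realize the upper limit in (2). Then (2) follows from \eqref{final}. \qed

\medskip
\noindent\textbf{Proof of Theorem \ref{T1}-(3),(4):}

Assertion (4) follows from Proposition \ref{kam}, since $\mathcal E(V)=\frac\epsilon2\|\Psi\|_2^2+\av{W(V)}$ and $e_0=-100\alpha a^4$.

Let $u$ be a Bohr almost periodic ground state. The integrand in (2) is nonnegative and almost periodic with zero mean, so it vanishes identically. Thus $u$ agrees on every ball with an element of $\mathcal Q_\epsilon$. This family is compact for locally uniform convergence, so $u\in\mathcal Q_\epsilon$. By (4), the spectrum of $u$ contains two nonzero vectors $\xi$ and $\tau\xi$. They cannot belong to a common lattice, so $u$ is not periodic. \qed

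\medskip
\noindent\textbf{Proof of Theorem \ref{T2}:}

For a small $\eta>0$, let $W^\circ$ be the potential with the parameters $\gamma^\circ=\gamma/(1-4\eta)$ and $r^\circ=-\frac8{93}(\gamma^\circ)^2$. Then
$$W(v)\ge\eta(v^2+v^4)+(1-4\eta)W^\circ(v).$$
The potential $W^\circ$ corresponds to $\alpha=0$ in \eqref{par}. By the proofs of Lemmas \ref{null} and \ref{sos},
$$\av{W^\circ(v)}=\mathcal S(v)-\av{Hv\,\Xi(v)},\qquad\mathcal S\ge0,$$
where $\Xi$ is a sum of multilinear operators of degrees one to three whose kernels are finite measures. H\"older's and Young's inequalities give \eqref{pre}, with $\psi=0$, $e_0=0$ and $d=|v|$. The truncation argument of Proposition \ref{limit} then yields
$$\av{W(v)}+M\|Hv\|_2^2\ge c\av{v^2+v^4}.$$
Since $\|Hv\|_2\le\|Lv\|_2$, the theorem follows for $\epsilon\le1/(2M)$. \qed

\end{document}
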